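\documentclass{amsart}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Few ordered products]{Sequences with few ordered products are almost cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H os, Ginzburg and Ziv proved that among any $2n-1$ elements of a cyclic group of order $n$ there are $n$ with product $1$. In 1976 Olson extended this to all groups of order $n$, allowing the chosen terms to be rearranged, and conjectured that no rearrangement is necessary. We prove Olson's conjecture for every finite group. It follows from a structure theorem valid in arbitrary groups. If $a\neq b$ and the ordered products of $a$ terms of a sequence of length $a+b$ take at most $\min(a,b)$ values, then the sequence is close to a repetition of one element, and one of these products is the $a$-th power of a term. Some questions are posed at the end.
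\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and let $V=(g_1,\dots,g_t)$ be a finite sequence of elements of $G$. We call $V$ a \emph{word}, we call its terms \emph{letters}, and we put $|V|=t$. For an integer $a$ define
\[
P_V(a)=\{g_{i_1}g_{i_2}\cdots g_{i_a}\mid 1\le i_1<i_2<\dots<i_a\le t\}.
\]
The factors are always multiplied in the order in which they stand in $V$. Note that $P_V(0)=\{1\}$, and that $P_V(a)$ is empty if $a<0$ or $a>t$.

By the theorem of Erd\H os, Ginzburg and Ziv \cite{EGZ}, if $G$ is Abelian of order $n$ and $|V|=2n-1$, then $1\in P_V(n)$. Olson \cite{olson76} proved that in an arbitrary group of order $n$ some $n$ of the $2n-1$ letters have product $1$ after a suitable rearrangement. He conjectured that the rearrangement can be dispensed with; see also Caro's survey \cite{caro}.

The version with rearrangement has been sharpened many times. Recently Qu \cite{qu} showed that $3n/2$ letters suffice for it whenever $G$ is not cyclic. Much less is known when the order is fixed. For $p$-groups Olson's conjecture follows from the nilpotency of the augmentation ideal, by the argument of \cite{olson69} and \cite{dimitrov}. A note of Sury \cite{sury} reports an affirmative answer for solvable groups. We know of no proof for finite groups in general, and we use none of these special cases.

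We prove the conjecture in full.

\begin{theo}
\label{main}
Let $G$ be a finite group of order $n$ and let $g_1,\dots,g_{2n-1}\in G$. Then there are indices $i_1<i_2<\dots<i_n$ such that $g_{i_1}g_{i_2}\cdots g_{i_n}=1$.
\end{theo}

In contrast to Qu's result, the number $2n-1$ is best possible for many non-cyclic groups. Suppose that all Sylow subgroups of $G$ are cyclic. Then $G$ has elements $x$ and $y$ whose orders are coprime and have product $n$. The equation $x^iy^{n-i}=1$ forces $n\mid i$. Hence the word formed by $n-1$ copies of $x$ followed by $n-1$ copies of $y$ has no $n$ letters with ordered product $1$.

Theorem \ref{main} is deduced from a statement in which the order of the group plays no role.

\begin{theo}
\label{power}
Let $G$ be any group, let $a\neq b$ be non-negative integers, and let $V$ be a word of length $a+b$ over $G$. If $|P_V(a)|\le\min(a,b)$, then $g^a\in P_V(a)$ for some letter $g$ of $V$.
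\end{theo}

For Abelian groups this is contained in a theorem of Hamidoune \cite{hamidoune03}, which needs no assumption $a\ne b$. In general the assumption cannot be dropped. In the free product of $\langle s\rangle$ of order $2$ and an infinite cyclic group $\langle y\rangle$, put $x=sy$ and $z=y^{-1}xy$. Then $xy=yz$ and $xz=y^2$. For $V=(x,x,y,y,z,z)$ these relations give $P_V(3)=\{sy^3,\,ysy^2,\,sysy^2\}$, and this set contains none of $x^3$, $y^3$, $z^3$.

Theorem \ref{power} also gives an ordered version of a theorem that Bollob\'as and Leader \cite{BL} proved for Abelian groups of order $a$.

\begin{coro}
\label{BLcor}
Let $0\le b<a$, and let $V$ be a word of length $a+b$ over a group whose exponent divides $a$. If $1\notin P_V(a)$, then $|P_V(a)|\ge b+1$.
\end{coro}

The proof has a parallel in the work of Heged\H us, Mar\'oti and Pyber \cite{HMP}. They show that a finite group whose Noether number is close to the general upper bound must be almost cyclic. In their treatment of affine groups, which builds on Cziszter and Domokos \cite{CzD}, a monomial is cut into rows whose sizes change strictly unless a row is invariant. A zero-sum lemma of Kemperman--Scherk type bounds what remains.

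Our argument concerns words rather than groups. Adding a letter either enlarges a certain product set or leaves it invariant under a map $g\mapsto xgy^{-1}$. It turns out that a word with few products consists of an \emph{almost cyclic} block, which behaves like a repetition of one letter, and two margins of controlled length. This is Theorem \ref{structure}. No theorem of \cite{HMP} is needed, nor is the classification of finite simple groups. The only outside results used in the proof are the two addition theorems stated next.

\section{Product sets}
\label{productsection}

In this section we recall two classical theorems, valid in every group, and put the first into the form in which it will be applied.

\begin{theo}[Kemperman \cite{kemperman}]
\label{kemp}
Let $A$ and $B$ be finite non-empty subsets of a group. If some element can be written in exactly one way as $ab$ with $a\in A$ and $b\in B$, then $|AB|\ge|A|+|B|-1$.
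\end{theo}

\begin{theo}[Olson \cite{olson84}]
\label{half}
Let $X$ and $C$ be finite non-empty subsets of a group with $1\in C$. If $|XC|<|X|+|C|/2$, then $XC=X\langle C\rangle$.
\end{theo}

See \cite{hamidoune08} for an isoperimetric proof of Theorem \ref{half}.

\begin{lemm}
\label{absorb}
Let $F$, $X$, $Y$ be finite subsets of $G$ with $YX\subseteq F$. Let $X'\subseteq X$ and $z\in G$ satisfy $zX'\subseteq F$. If $|Y|+|X'|>|F|$, then $zX\subseteq F$.
\end{lemm}

\begin{proof}
Suppose that $zc\notin F$ for some $c\in X$. Then $z\notin Y$ and $c\notin X'$. Put $A=Y\cup\{z\}$ and $B=X'\cup\{c\}$. Every pair in $A\times B$ other than $(z,c)$ has its product in $F$. So $AB\subseteq F\cup\{zc\}$, and $zc$ has exactly one representation. Theorem \ref{kemp} gives $|F|+1\ge|Y|+|X'|+1$, a contradiction.
\end{proof}

\section{Almost cyclic words}
\label{cyclicsection}

Here we define almost cyclic words and study what happens when letters are attached to them.

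The symbols $L$, $N$, $R$, $V$, $W$ always denote words, and juxtaposition with a word means concatenation. If $I$ is a set of positions in a word $L$, we write $I\subseteq L$, and $g_I$ denotes the ordered product of the letters in these positions. For letters $x$ and $y$ we have
\begin{equation}
\label{rec}
\begin{aligned}
P_{xV}(\alpha)&=P_V(\alpha)\cup xP_V(\alpha-1),\\
P_{Vy}(\alpha)&=P_V(\alpha)\cup P_V(\alpha-1)y.
\end{aligned}
\end{equation}

\begin{defi}
Let $N$ be a non-empty word with first letter $u$ and last letter $v$. Let $T$ be a finite subset of $G$, and put $k=|T|-1$ and $h=|N|-2k$. We say that $N$ is \emph{almost cyclic}, with \emph{core} $T$ and \emph{surplus} $h$, if $h\geq1$ and
\begin{itemize}
\item $uT=Tv$;
\item $P_N(\alpha)\subseteq u^\alpha T$ for every $\alpha$;
\item $P_N(\alpha)=u^\alpha T$ whenever $k\le\alpha\le k+h$.
\end{itemize}
\end{defi}

Taking $\alpha=0$ shows that $1\in T$. Also $u^\alpha T=Tv^\alpha$ for every integer $\alpha$. A constant word is almost cyclic with core $\{1\}$.

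Fix an almost cyclic word $N$, with $u,v,T,k,h$ as above. For words $L$ and $R$ put
\[
B_L=\{g_Iu^{-|I|}\mid I\subseteq L\},\qquad C_R=\{v^{-|J|}g_J\mid J\subseteq R\}.
\]
Both sets contain $1$. Moreover $B_{xL}=B_L\cup xB_Lu^{-1}$ and $C_{Ry}=C_R\cup v^{-1}C_Ry$. For $V=LNR$ and any integer $\alpha$ put
\[
E_V(\alpha)=B_L\,u^\alpha T\,C_R=\bigcup_{I\subseteq L,\ J\subseteq R}g_I\,u^{\alpha-|I|-|J|}T\,g_J .
\]
This set depends on the factorization of $V$, which will always be clear. It contains both $P_V(\alpha)$ and $u^\alpha$, and \eqref{rec} remains true with $E$ in place of $P$. We call $\alpha$ \emph{full} for $V$ if $P_V(\alpha)=E_V(\alpha)$.

We call $L$ \emph{expanding} if the sets $B_{L'}T$ increase strictly as $L'$ runs through the final segments of $L$, starting with the empty one. Likewise $R$ is \emph{expanding} if the sets $TC_{R'}$ increase strictly as $R'$ runs through the initial segments of $R$. For expanding $L$ and $R$ and every integer $\alpha$ we have
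\begin{equation}
\label{sizes}
\begin{aligned}
|B_L|&\ge|L|+1,&\qquad |B_Lu^\alpha T|=|B_LT|&\ge k+1+|L|,\\
|C_R|&\ge|R|+1,&\qquad |u^\alpha TC_R|=|TC_R|&\ge k+1+|R|.
\end{aligned}
\end{equation}

Reversing all words and replacing $G$ by its opposite group leaves the sets $P_V(\alpha)$ and $E_V(\alpha)$ unchanged and exchanges the roles of $L$ and $R$. Thus each statement below has a mirror image.

\begin{lemm}
\label{oneside}
Let $R$ be expanding with $|R|\le h$. Let $\alpha$ be an integer such that $\mu=\min(\alpha,|NR|-\alpha)$ is at least $k$. Then $P_{NR}(\alpha)=u^\alpha TC_R$ or $|P_{NR}(\alpha)|\ge\mu+1$.
\end{lemm}

\begin{proof}
Put $i=\min(|R|,\mu-k)$, and let $R'$ consist of the first $i$ letters of $R$. Put $\beta=\min(\alpha,k+h)$. Since $\alpha\ge k+i$ and $i\le h$, we have $k+i\le\beta\le k+h$. Therefore $k\le\beta-|J|\le k+h$ for all $J\subseteq R'$, and so $P_{NR'}(\beta)=u^\beta TC_{R'}$.

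From $2k+h+|R|-\alpha\ge k+i$ we get $0\le\alpha-\beta\le|R|-i$. If $i=|R|$, then $\beta=\alpha$ and the first alternative holds. Otherwise $i=\mu-k$. Choosing any $\alpha-\beta$ of the last $|R|-i$ letters of $R$, we see that $P_{NR}(\alpha)$ contains a translate of $u^\beta TC_{R'}$. By \eqref{sizes} this set has at least $k+1+i=\mu+1$ elements.
\end{proof}

The next proposition shows that fullness is inherited as long as there are few products.

\begin{prop}
\label{step}
Let $V=xL'NR$, where $L'$ and $R$ are expanding and $|R|\le h$. Let $0\le\alpha\le|V|$ and suppose that $|P_V(\alpha)|\le\min(\alpha,|V|-\alpha)$. If $\alpha$ or $\alpha-1$ is full for $L'NR$, then $\alpha$ is full for $V$.
\end{prop}

\begin{proof}
Put $L=xL'$, $s=|L|$, $F=P_V(\alpha)$ and $X=u^\alpha TC_R$. We must show that $B_LX\subseteq F$.

If $\alpha$ is full for $L'NR$, put $Y=B_{L'}$. Otherwise put $Y=xB_{L'}u^{-1}$. In both cases $YX\subseteq F$ by \eqref{rec}. By \eqref{sizes} we have $|Y|\ge s$ and $|F|\ge|Yu^\alpha T|\ge k+s$.

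Let $I\subseteq L$, and put $z=g_Iu^{-|I|}$ and $X'=u^{|I|}P_{NR}(\alpha-|I|)$. Then $X'\subseteq X$ and $zX'\subseteq F$. Since $0\le|I|\le s$, the number $\mu=\min(\alpha-|I|,\,|NR|-\alpha+|I|)$ satisfies
\[
\mu\ge\min(\alpha,|V|-\alpha)-s\ge|F|-s\ge k.
\]
By Lemma \ref{oneside}, either $X'=X$ or $|X'|\ge|F|-s+1>|F|-|Y|$. In the first case $zX\subseteq F$ at once. In the second case this follows from Lemma \ref{absorb}. As $z$ was an arbitrary element of $B_L$, the proof is complete.
\end{proof}

\section{A reduction to shorter words}
\label{reductionsection}

We now formulate the property that will be proved by induction, and show that it survives the addition of one letter. In this section and the next, $q$ is a fixed positive integer.

An \emph{index} of a word $V$ is an integer $\alpha$ with $0\le\alpha\le|V|$. Its \emph{level} is $\min(\alpha,|V|-\alpha,q)$. The largest possible level is
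\[
w(V)=\min(\lfloor|V|/2\rfloor,\,q),
\]
and the indices of this level are called \emph{central}. An index $\alpha$ is \emph{narrow} if $|P_V(\alpha)|$ does not exceed the level of $\alpha$. Put
\[
f(V)=\min\{|P_V(\alpha)|\mid \alpha\text{ is a central index of }V\}.
\]
The word $V$ is \emph{narrow} if $f(V)\le w(V)$.

\begin{lemm}
\label{levels}
Let $W$ be obtained from $V$ by deleting the first or the last letter, and let $\alpha$ be an index of $V$ of level $\lambda$. Then one of the following holds.
\begin{enumerate}
\item[(a)] One of $\alpha-1$ and $\alpha$ is an index of $W$ of level $\lambda$.
\item[(b)] $|V|=2\alpha=2\lambda$, and the central indices of $W$ are $\alpha-1$ and $\alpha$.
\end{enumerate}
Furthermore $f(W)\le f(V)$.
\end{lemm}

\begin{proof}
If $\alpha>\lambda$, then $\alpha-1$ has level $\lambda$ in $W$. If $|V|-\alpha>\lambda$, then $\alpha$ has level $\lambda$ in $W$. Otherwise (b) holds. In particular, if $\alpha$ is central for $V$, then $\alpha-1$ or $\alpha$ is central for $W$. The last assertion now follows from \eqref{rec}.
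\end{proof}

\begin{defi}
A factorization $V=LNR$ of a narrow word $V$ is \emph{good} if
\begin{enumerate}
\item[(G1)] $N$ is almost cyclic, with surplus $h$, say;
\item[(G2)] $L$ and $R$ are expanding and have length at most $h$;
\item[(G3)] every narrow index of $V$ of level at least $f(V)-1$ is full.
\end{enumerate}
\end{defi}

A central index $c$ of a narrow word $V$ with $|P_V(c)|=f(V)$ is narrow and has level $w(V)\ge f(V)$. So (G3) implies that $c$ is full. This will be used repeatedly.

\begin{lemm}
\label{recognize}
Let $V$ be a narrow word with first letter $x$ and last letter $y$. Let $D\subseteq G$ satisfy $|D|=f(V)$ and $xD=Dy$. Suppose that $P_V(\alpha)\subseteq x^\alpha D$ for all $\alpha$, with equality for every narrow index of level at least $f(V)-1$. Then $V$ is almost cyclic with core $D$, and the factorization of $V$ with $L$ and $R$ empty is good.
\end{lemm}

\begin{proof}
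Put $k=|D|-1$. Then $k<w(V)$, so $k<q$ and $|V|-2k\ge2$. Let $k\le\alpha\le|V|-k$. The level of $\alpha$ is at least $k$. If $\alpha$ is narrow, then $P_V(\alpha)=x^\alpha D$ by assumption. If not, then $|P_V(\alpha)|\ge k+1=|D|$, and equality holds again. This gives (G1). Conditions (G2) and (G3) are clear.
\end{proof}

Consider the two words obtained from $V$ by deleting its first or its last letter. We write $V^-$ for the one with the smaller value of $f$. If the two values agree, either word may be taken as $V^-$.

\begin{theo}
\label{extend}
Suppose that $V$ and $V^-$ are narrow. If $V^-$ has a good factorization, then so does $V$.
\end{theo}

\begin{proof}
By symmetry we may assume that $V=xV^-$. Let $V^-=L'NR$ be a good factorization, with $u,v,T,k,h$ attached to $N$ as before. Put $L=xL'$, and let $y$ be the last letter of $V$.

We first check that $V=LNR$ satisfies (G3). Let $\alpha$ be a narrow index of $V$ of level $\lambda\ge f(V)-1$, and apply Lemma \ref{levels}. In case (a), one of $\alpha-1$ and $\alpha$ has level $\lambda\ge f(V^-)-1$ in $V^-$. It is narrow by \eqref{rec}, and hence full. In case (b), one of the two central indices $\alpha-1$ and $\alpha$ of $V^-$ is full. In either case $\alpha$ is full for $V$ by Proposition \ref{step}.

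If $L$ is expanding and $|L|\le h$, we are done. In the two remaining cases we will find a set $D$ such that
\begin{equation}
\label{goal}
xD=Dy\quad\text{and}\quad E_V(\alpha)=x^\alpha D\ \text{ for all }\alpha.
\end{equation}
This is sufficient. Indeed, choose a central index $c$ with $|P_V(c)|=f(V)$. It is full, so \eqref{goal} gives $|D|=f(V)$. Lemma \ref{recognize} then applies because of (G3).

\smallskip
\emph{Suppose first that $L$ is not expanding.} Put $X=B_{L'}T$. Then
\[
X=B_LT=X\cup xXv^{-1},
\]
so $xX=Xv$. With $D=XC_R$ we obtain
\[
E_V(\alpha)=E_{V^-}(\alpha)=Xv^\alpha C_R=x^\alpha D
\]
for all $\alpha$. In particular $f(V^-)=|D|$.

Write $V=Wy$, and let $\alpha$ be a central index of $W$. By the choice of $V^-$ we have $|P_W(\alpha)|\ge f(W)\ge|D|$. Since $P_W(\alpha)\subseteq x^\alpha D$, these two sets are equal. Now
\[
x^\alpha Dy=P_W(\alpha)y\subseteq P_V(\alpha+1)\subseteq x^{\alpha+1}D.
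\]
Hence $Dy=xD$, and \eqref{goal} holds.

\smallskip
\emph{Suppose finally that $L$ is expanding and $|L|=h+1$.} Put $t=|R|$ and
\[
F=P_V(c),\qquad X=B_Lu^cT,\qquad X'=B_{L'}u^{c-1}T.
\]
As $c$ is full, $F=XC_R\supseteq X$. Since $V$ is narrow,
\[
|F|\le|V|/2=k+h+(t+1)/2 .
\]
By \eqref{sizes} we have $|X|\ge k+h+2$ and $|X'|\ge k+h+1$. Therefore
\begin{equation}
\label{holes}
|F|-|X|\le\frac{t-3}{2}\qquad\text{and}\qquad|F|-|X'|\le\frac{t-1}{2}.
\end{equation}
In particular $t\ge3$, so we may write $R=R'y$. Put $F'=X'C_{R'}=E_{L'NR'}(c-1)$. By \eqref{rec} for the sets $E$, both $xF'$ and $F'y$ are contained in $E_V(c)=F$. In particular $|F'|\le|F|$.

We have $|C_R|\ge t+1$ and $|C_{R'}|\ge t$. So Theorem \ref{half} and \eqref{holes} give
\[
F=X\langle C_R\rangle\qquad\text{and}\qquad F'=X'H,\quad\text{where }H=\langle C_{R'}\rangle\le\langle C_R\rangle.
\]
Thus $F$ and its subset $xF'$ are both unions of left cosets of $H$. Their sizes differ by at most $(t-1)/2$, which is less than $|H|$. Hence $xF'=F$. Comparing sizes, also $F'y=F$. It follows that $xF=xF'y=Fy$.

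Let $S=\{g\in G\mid Fg=F\}$. The right stabilizer of $xF$ is $S$, and that of $Fy$ is $y^{-1}Sy$. So $y$ normalizes $S$. Moreover $v^{-1}y\in C_R\subseteq S$. Consequently, for every integer $j$, we have $Fv^j=Fy^j$, and this set is invariant under right multiplication by $S$. Therefore
\[
E_V(c+j)=Xv^jC_R\subseteq Fy^j .
\]
To prove equality, let $g\in Fy^j$. The subset $gC_R^{-1}$ of $Fy^j$ has at least $t+1$ elements. By \eqref{holes}, the subset $Xv^j$ misses at most $(t-3)/2$ elements of $Fy^j$. So the two subsets meet, and $g\in Xv^jC_R$.

We have shown that $E_V(c+j)=Fy^j=x^jF$ for all $j$. Thus \eqref{goal} holds with $D=x^{-c}F$.
\end{proof}

\section{Narrow words}
\label{narrowsection}

This section is devoted to the following structure theorem.

\begin{theo}
\label{structure}
Let $V$ be a narrow word whose length is odd or greater than $2q$. Then $V$ has a good factorization.
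\end{theo}

We use induction on $|V|$. Among words of the same length, we use downward induction on the length of the longest constant initial segment. If $V$ is constant, then it is almost cyclic with core $\{1\}$ and all of its indices are full. So assume that $V$ is not constant.

\subsection{The case when $|V|\ge2q+2$}

Here $w(V^-)=w(V)=q$, so $V^-$ is narrow by Lemma \ref{levels}. Its length exceeds $2q$, so by induction it has a good factorization. Theorem \ref{extend} finishes this case.

In the remaining cases $|V|=2m+1$ with $1\le m\le q$. Write $V=xV'y$. The central indices of $V$ are $m$ and $m+1$, and those of $V'$ are $m-1$ and $m$. By Lemma \ref{levels} we have $f(V')\le f(V)\le m$.

\subsection{The case when $f(V')\le m-1$}

The word $W=V^-$ has length $2m$ and satisfies $f(W)\le m$, so it is narrow. The word $V'$ arises from $W$ by deleting an end letter. Hence
\[
f(W^-)\le f(V')\le m-1=w(W^-).
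\]
Thus $W^-$ is narrow of odd length, and by induction it has a good factorization. Now apply Theorem \ref{extend}, first to $W$ and then to $V$.

\subsection{The case when $f(V')=m$}

By Lemma \ref{levels}, $f$ takes the value $m$ on each of $xV'$, $V'y$ and $V$. Choose $c\in\{m,m+1\}$ such that $F=P_V(c)$ has $m$ elements. The set $P_{V'}(c-1)$ has at least $m$ elements, so
\[
F=xP_{V'}(c-1)=P_{V'}(c-1)y,\qquad\text{whence}\qquad xF=Fy.
\]

Put $W=xV'$ and $V^*=xW=xxV'$. Then
\[
P_{V^*}(c)=P_{V'}(c)\cup xP_{V'}(c-1)\cup x^2P_{V'}(c-2).
\]
The first two sets on the right lie in $F$. So does the third, because $xP_{V'}(c-2)y\subseteq F$ and $xFy^{-1}=F$. Hence $P_{V^*}(c)=F$. Since $f(V^*)\ge f(V')$, we get $f(V^*)=m$, and $V^*$ is narrow.

The word $V^*$ has the same length as $V$ and a longer constant initial segment. By induction it has a good factorization $V^*=LNR$. The index $c$ is full for it, that is, $E_{V^*}(c)=F$.

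\smallskip
\emph{Suppose that $L$ is not empty,} say $L=xL'$. Then $W$ is narrow and $W=L'NR$. We claim that this factorization is good. Conditions (G1) and (G2) are inherited from $V^*$.

The indices of $W$ of level at least $m-1$ are $m-1$, $m$ and $m+1$. The sets $P_W(m-1)$ and $P_W(m+1)$ contain $P_{V'}(m-1)$ and $xP_{V'}(m)$ respectively. So they have at least $m$ elements, and the indices $m\pm1$ are not narrow. Next,
\[
F=E_W(c)\cup xE_W(c-1),
\]
and $m\in\{c-1,c\}$. Hence $|E_W(m)|\le m=|P_W(m)|$, so $m$ is full for $W$. This proves the claim.

As $f(W)=f(V'y)$, we may take $V^-=W$. Theorem \ref{extend} then gives a good factorization of $V$.

\smallskip
\emph{Suppose that $L$ is empty.} Then $x$ is the first letter of $N$. Let $T$ be the core of $N$ and put $D=TC_R$. We have $E_{V^*}(\alpha)=x^\alpha D$ for all $\alpha$. In particular $F=x^cD$. So $|D|=m=f(V)$, and $xF=Fy$ gives $xD=Dy$.

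For all $\alpha$ we have $P_W(\alpha)\subseteq P_{V^*}(\alpha)\subseteq x^\alpha D$. Therefore
\[
P_V(\alpha)=P_W(\alpha)\cup P_W(\alpha-1)y\subseteq x^\alpha D .
\]
The indices of $V$ of level at least $m-1$ are those with $m-1\le\alpha\le m+2$. For each of them $P_V(\alpha)$ contains a translate of $P_{V'}(m-1)$ or of $P_{V'}(m)$. It thus has at least $m$ elements and equals $x^\alpha D$. By Lemma \ref{recognize}, $V$ has a good factorization.

This completes the proof of Theorem \ref{structure}. \qed

\section{Proofs of the three main results}

\begin{proof}[Proof of Theorem \ref{power}]
Put $q=\min(a,b)$. Since $P_V(a)$ is not empty, $q\ge1$. Since $a\neq b$, we have $|V|>2q$. The index $a$ has level $q$ and is narrow. Hence $V$ is narrow and $f(V)\le q$.

By Theorem \ref{structure} there is a good factorization $V=LNR$, and $a$ is full by (G3). If $u$ is the first letter of $N$, then $u^a\in E_V(a)=P_V(a)$.
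\end{proof}

\begin{proof}[Proof of Corollary \ref{BLcor}]
If $|P_V(a)|\le b$, then by Theorem \ref{power} the set $P_V(a)$ contains an $a$-th power. Every $a$-th power equals $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V=(g_1,\dots,g_{2n-1})$ and suppose that $1\notin P_V(n)$. The exponent of $G$ divides $n$. Corollary \ref{BLcor}, with $a=n$ and $b=n-1$, gives $|P_V(n)|\ge n$. This is impossible, since $P_V(n)\subseteq G\setminus\{1\}$.
\end{proof}

\section{Questions}

For a finite group $G$ of order $n$, let $e(G)$ be the least integer $t$ such that $1\in P_V(n)$ for every word $V$ of length $t$. We have shown that $e(G)\le2n-1$, with equality if all Sylow subgroups of $G$ are cyclic. The first two questions ask for converses in the spirit of \cite{HMP}.

\begin{question}
Does $e(G)=2|G|-1$ imply that all Sylow subgroups of $G$ are cyclic?
\end{question}

\begin{question}
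Let $\epsilon>0$. Is there a $\delta>0$ such that every finite group $G$ with $e(G)\ge(1+\epsilon)|G|$ has cyclic subgroups $A$ and $B$ with $|AB|\ge\delta|G|$?
\end{question}

\begin{question}
For which words $V$ of length $2a$ does the conclusion of Theorem \ref{power} fail although $|P_V(a)|\le a$?
\end{question}

\end{document}
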